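\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Unique continuation for planar elliptic systems]{Unique Continuation for Planar Elliptic Systems with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong unique continuation for second order elliptic equations in the plane whose principal part is real and only bounded and measurable, and whose lower order terms are complex. More generally, we treat systems of any size with a common real principal part, in divergence or non-divergence form. In the divergence case we obtain a three ball inequality. The proofs rest on a conformally invariant estimate for Dirac type systems with $L^2$ potentials, which we derive by averaging over randomly perturbed scalar projections of the solution. An example shows that the hypothesis of a common principal part cannot be dropped.
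\end{abstract}

\maketitle

\section{Introduction}

Unique continuation for elliptic equations with non-analytic coefficients goes back to Carleman \cite{C}. For second order equations with a real Lipschitz principal part, it holds in every dimension, see \cite{AKS,KT}. The proofs use weighted inequalities, so it makes no difference whether the lower order terms are real or complex. In dimension at least three, H\"older continuity of the principal part is not enough, by the examples of Pli\'s \cite{P}, Miller \cite{Mi} and Filonov \cite{F}.

In the plane there is a second method, which needs no regularity of the principal part. It comes from the representation theorem of Bers and Nirenberg \cite{BN} and Bojarski \cite{B}: after a quasiconformal change of variables, a solution of a first order elliptic system for two real unknowns is a holomorphic function times a factor without zeros. This was applied to equations in divergence form in \cite{AM}, and quantitative versions can be found in \cite{AE}. Alessandrini \cite{A} proved strong unique continuation for the general equation in divergence form with a measurable principal part and \emph{real} lower order terms.

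The second method is tied to one real equation. A complex potential or a magnetic field couples the real and imaginary parts of the solution, and the representation theorem no longer applies. Complex potentials can also behave differently from real ones, as Meshkov \cite{Mes} found for decay at infinity. To our knowledge, it has been open whether unique continuation holds in the plane for a measurable principal part and complex lower order terms, even for $\dv(\sigma\nabla u)=Vu$ with a bounded complex $V$. We show that it does.

Here is the precise setting. Let $\Omega\subset\R^2$ be open and connected. Let $\sigma$ be a measurable field of real $2\times2$ matrices on $\Omega$, not necessarily symmetric, with
\begin{equation}\label{ell}
\sigma(x)\xi\cdot\xi\geq\lambda|\xi|^2,\qquad |\sigma(x)\xi|\leq\lambda^{-1}|\xi|\qquad(\xi\in\R^2)
\end{equation}
for some $0<\lambda\leq1$. We consider weak solutions $u\in W^{1,2}_{loc}(\Omega;\R^m)$ of
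\begin{equation}\label{sys}
\partial_i(\sigma_{ij}\partial_ju+A_iu)=B_j\partial_ju+Vu.
\end{equation}
Repeated indices are summed over $1,2$. The coefficients $A_i$, $B_j$, $V$ are fields of real $m\times m$ matrices, and for some $2<p<\infty$,
\begin{equation}\label{low}
\|A\|_{L^p(\Omega)}+\|B\|_{L^p(\Omega)}+\|V\|_{L^{p/2}(\Omega)}\leq\Lambda.
\end{equation}

For $m=1$ this is the equation of \cite{A}. The case $m=2$ contains all scalar equations with complex lower order terms. Among them is the magnetic Schr\"odinger equation
\begin{equation}\label{mag}
(\nabla-i\mathbf a)\cdot\sigma(\nabla-i\mathbf a)u=Vu,\qquad \mathbf a\in L^p,\quad V\in L^{p/2}.
\end{equation}

We say that $u$ \emph{vanishes to infinite order} at $x_0$ if $\|u\|_{L^2(B_r(x_0))}=O(r^k)$ as $r\to0$, for every $k$. Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{ell} and \eqref{low}. There are $R_0=R_0(\lambda,m,p,\Lambda)>0$ and $C=C(\lambda,m,p)\geq1$ such that every weak solution of \eqref{sys} satisfies
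\begin{equation}\label{three}
\|u\|_{L^2(B_{R/4}(x_0))}\leq e\,\|u\|_{L^2(B_r(x_0))}^{\theta}\|u\|_{L^2(B_R(x_0))}^{1-\theta},\qquad \theta=\frac1{C\log(R/r)},
\end{equation}
whenever $\overline{B_R(x_0)}\subset\Omega$, $R\leq R_0$ and $0<r\leq R/4$. If $u$ vanishes to infinite order at a point, or vanishes on a set of positive measure, then $u\equiv0$.
\end{thm}

Harmonic polynomials show that the dependence of $\theta$ on $R/r$ is optimal up to the value of $C$. The theorem implies, for instance, that \eqref{mag} has no nontrivial compactly supported solution in $\R^2$. In higher dimensions such solutions exist even for $\mathbf a=0$ and constant $V$, see \cite{F}.

The qualitative statement also holds in non-divergence form.

\begin{thm}\label{nondiv}
Let $(a_{ij})$ be real, symmetric and measurable, and let it satisfy \eqref{ell}. Let $0\leq b\in L^p_{loc}(\Omega)$ with $p>2$, and suppose that $u\in W^{2,2}_{loc}(\Omega;\R^m)$ satisfies
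\[
|a_{ij}\partial_i\partial_ju|\leq b\,(|\nabla u|+|u|)\qquad\text{a.e. in }\Omega.
\]
If $u$ vanishes to infinite order at a point, or vanishes on a set of positive measure, then $u\equiv0$.
\end{thm}

Both theorems come from first order systems. Write $\nabla^\perp=(\partial_2,-\partial_1)$. For $f:\Omega\to\C^m$ define, component by component,
\[
\D f=\sigma\nabla(\re f)-\nabla^\perp(\im f).
\]
We study the Dirac type inequality
\begin{equation}\label{dirac}
|\D f|\leq W|f|\qquad\text{a.e.},
\end{equation}
where $W\geq0$. For $\sigma=I$ it reads $2|\bar\partial f|\leq W|f|$. This covers the Dirac equation with a matrix potential, and unique continuation is then known for $W\in L^2$, see \cite{PZ}. For measurable $\sigma$ we prove the following conformally invariant estimate.

\begin{thm}\label{loglog}
Assume \eqref{ell}, and let $W\in L^2_{loc}(\Omega)$. Suppose that $f\in W^{1,2}_{loc}(\Omega;\C^m)$ satisfies \eqref{dirac}, that $|f|\leq1/20$, and that $f\not\equiv0$. Then $f\neq0$ almost everywhere, $\log\log(1/|f|)\in W^{1,2}_{loc}(\Omega)$, and
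\begin{equation}\label{logest}
\int_\Omega\eta^2\frac{|\nabla f|^2}{|f|^2\log^2|f|}\leq C(\lambda,m)\int_\Omega\left(|\nabla\eta|^2+\eta^2W^2\right)
\end{equation}
for every $\eta\in C_c^\infty(\Omega)$.
\end{thm}

The bound $1/20$ is a normalization, since \eqref{dirac} is preserved when $f$ is multiplied by a real constant. If the potential is slightly more integrable, then a negative power of $|f|$ is integrable.

\begin{thm}\label{negpower}
Assume \eqref{ell} in $B_1$, and let $2<p<\infty$. There are positive constants $\varepsilon_0,c,C$, depending only on $\lambda,m,p$, with the following property. Suppose that $f\in W^{1,2}(B_1;\C^m)$ satisfies \eqref{dirac} and that, for some $N\geq1$,
\[
\|W\|_{L^p(B_1)}\leq\varepsilon_0,\qquad |f|\leq1,\qquad \|f\|_{L^2(B_{1/2})}\geq e^{-N}.
\]
Then
\[
\int_{B_{1/2}}|f|^{-c/N}\leq C.
\]
\end{thm}

For $m=1$, estimates like \eqref{logest} are familiar from the theory of quasiregular maps. They are obtained by pulling back a weighted area form, see \cite{MV,OZ}, and see \cite{KO} for distortion inequalities with a lower order term. We use this device as well. For $m\geq2$, however, a distortion inequality for the whole map $f$ is not sufficient: by Rosay \cite{Ro}, unique continuation fails for $\C^2$-valued solutions of $|\bar\partial f|\leq\varepsilon|\partial f|$. Nor can we average over complex hyperplanes, as one does for holomorphic curves, because $\D$ is only real linear. The real projections $\alpha\cdot f$, $\alpha\in\R^m$, do commute with $\D$. But their values at a point can all lie on one line through the origin, and then the averages that we need diverge.

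The new step is to work with
\[
g=\alpha\cdot f+\beta\,\delta\,|f|,
\]
where $\alpha\in\R^m$ and $\beta\in\C$ are random and $\delta$ is small. The second term makes the distribution of $g$ two-dimensional, at the cost of an error in the equation. After averaging, the errors have the form $\delta|\nabla f|^2/|f|^2+W^2/\delta$. We control both by letting $\delta$ decrease with $|f|$. Theorem \ref{loglog} uses $\delta\sim|\log|f||^{-1}$, and Theorem \ref{negpower} uses $\delta\sim|\log|f||^{-2}$.

This argument needs all components of the solution to have the same principal part. So does the result.

\begin{thm}\label{example}
There are an open interval $I\ni0$, continuous functions $a_1,a_2:I\to[\frac12,2]$, and $u=(u_1,u_2)\in C^\infty(I\times\R;\R^2)$ such that
\[
|\partial_x^2u_j+a_j(x)\partial_y^2u_j|\leq C(|\nabla u|+|u|),\qquad j=1,2,
\]
and $u=0$ for $x\leq0$, but $u\not\equiv0$.
\end{thm}

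\section{Dirac type systems and their scalar projections}

This section collects the elementary facts on which the estimates are based. All norms of vectors and gradients are Euclidean. In Sections 2 and 3, the positive constants $c,C$ depend only on $\lambda$ and $m$. Later they may also depend on $p$.

For a complex valued function $g=a+ib$, let $J(g)=\nabla a\cdot\nabla^\perp b$ be its Jacobian determinant. Put $K=6\lambda^{-3}$.

\begin{lm}\label{dist}
Every $g\in W^{1,2}_{loc}(\Omega;\C)$ satisfies, almost everywhere,
\[
|\D g|\leq K|\nabla g|,\qquad |\nabla g|^2\leq KJ(g)+K^2|\D g|^2.
\]
\end{lm}

\begin{proof}
The first inequality follows from \eqref{ell}. Since $\nabla^\perp b=\sigma\nabla a-\D g$, we have
\[
J(g)\geq\frac\lambda2|\nabla a|^2-\frac1{2\lambda}|\D g|^2,\qquad
|\nabla g|^2\leq\frac3{\lambda^2}|\nabla a|^2+2|\D g|^2.
\]
Together these give the second inequality.
\end{proof}

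We need Stokes' formula in the following form.

\begin{lm}\label{stokes}
Let $\omega$ be a smooth $1$-form near a closed disc in the plane of $\zeta=\xi_1+i\xi_2$, and write $d\omega=w\,d\xi_1\wedge d\xi_2$. Let $g$ take values in that disc.
\begin{enumerate}
\item[(a)] If $g\in W^{1,2}_{loc}(\Omega)$ and $\varphi\in C_c^\infty(\Omega)$, then $\int\varphi\,w(g)J(g)=-\int d\varphi\wedge g^*\omega$.
\item[(b)] If $g\in W^{1,2}(B_\rho)$ has its trace in $W^{1,2}(\partial B_\rho)$, then $\int_{B_\rho}w(g)J(g)=\int_{\partial B_\rho}g^*\omega$.
\end{enumerate}
\end{lm}

\begin{proof}
Formula (a) holds for the mollifications of $g$. They take values in the same disc and converge to $g$ in $W^{1,2}_{loc}$ and almost everywhere, so we can pass to the limit. For (b), extend $g$ outside $B_\rho$ to be constant on rays. The extension lies in $W^{1,2}_{loc}(\R^2)$, and its Jacobian vanishes outside $B_\rho$. Apply (a) with a radial $\varphi$ equal to $1$ on $B_\rho$.
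\end{proof}

Let $\alpha$ be uniformly distributed in the unit ball of $\R^m$. Let $\beta$ be independent of $\alpha$ and uniformly distributed in the unit disc of $\C$. We write $\PP$ and $\E$ for probability and expectation, and $\alpha\cdot z=\sum_k\alpha_kz_k$ for $z\in\C^m$. By rotation invariance,
\begin{equation}\label{onedim}
\text{for $a\in\R^m\setminus\{0\}$, the variable $\alpha\cdot a$ has a density bounded by $C/|a|$.}
\end{equation}

\begin{lm}\label{avg}
Let $z\in\C^m$, let $0<h\leq|z|$, and put $g=\alpha\cdot z+\beta h$.
\begin{enumerate}
\item[(a)] We have $|g|\leq2|z|$. For every Borel function $w\geq0$,
\[
\E\,w(g)\leq\frac C{h|z|}\int_{|\zeta|\leq2|z|}w.
\]
\item[(b)] There is $c_0=c_0(m)\in(0,1)$ such that, for every $P\in\C^m\otimes\R^2$,
\[
\E\left[|\alpha\cdot P|^2\,\mathbf 1_{\{|g|\geq c_0|z|\}}\right]\geq\frac{|P|^2}{2(m+2)}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
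The bound $|g|\leq2|z|$ is clear. One of the vectors $\re z$, $\im z$ has length at least $|z|/\sqrt2$. Hence \eqref{onedim} gives
\begin{equation}\label{smallball}
\PP(|\alpha\cdot z-\zeta|\leq s)\leq Cs/|z|\qquad(\zeta\in\C,\ s>0).
\end{equation}
The density of $g$ at $\zeta$ equals $(\pi h^2)^{-1}\PP(|\alpha\cdot z-\zeta|\leq h)$, which is at most $C/(h|z|)$. This proves (a).

Conditioning on $\beta$ and using \eqref{smallball}, we get $\PP(|g|<c_0|z|)\leq Cc_0$. Moreover, $|\alpha\cdot P|\leq|P|$ and $\E|\alpha\cdot P|^2=|P|^2/(m+2)$. Thus (b) holds when $c_0$ is small enough.
\end{proof}

The next lemma is the point where we use that $\D$ is the same operator on every component.

\begin{lm}\label{pointwise}
Let $f\in W^{1,2}_{loc}(\Omega;\C^m)$ satisfy \eqref{dirac}, and let $h\in W^{1,2}_{loc}(\Omega;\R)$. For $|\alpha|\leq1$ and $|\beta|\leq1$, the function $g=\alpha\cdot f+\beta h$ satisfies
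\begin{equation}\label{pw}
|\nabla g|^2+|\alpha\cdot\nabla f|^2\leq3KJ(g)+C\left(W^2|f|^2+|\nabla h|^2\right).
\end{equation}
\end{lm}

\begin{proof}
Since $\alpha$ is real, $\D g=\alpha\cdot\D f+\D(\beta h)$. Hence $|\D g|\leq W|f|+K|\nabla h|$. The left side of \eqref{pw} is at most $3|\nabla g|^2+2|\nabla h|^2$, so Lemma \ref{dist} gives the claim.
\end{proof}

\section{The logarithmic estimate}

Here we treat potentials in $L^2$. The weight we use is a regularized area form of the hyperbolic metric on the punctured disc.

\medskip
\noindent{\bf Proof of Theorem \ref{loglog}:}
We first prove \eqref{logest} under the assumption
\begin{equation}\label{away}
0<\tau\leq|f|\leq1/10,
\end{equation}
with a constant that does not depend on $\tau$. Put $\ell=\log(1/|f|)$, so that $\ell\geq\log10$. Let $\kappa=(c_0\tau)^2$, and for $|\zeta|\leq1/2$ define
\[
s(\zeta)=\log(|\zeta|^2+\kappa),\qquad \Phi=-\log(-s),\qquad w=\Delta\Phi.
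\]
The function $s$ is smooth, negative and subharmonic. Therefore
\begin{equation}\label{w1}
w=\frac{\Delta s}{|s|}+\frac{|\nabla s|^2}{s^2}\geq|\nabla\Phi|^2.
\end{equation}
Since $4|f|^2+\kappa\leq5|f|^2$, the divergence theorem gives
\begin{equation}\label{w2}
\int_{|\zeta|\leq2|f|}w\leq\frac{4\pi}{2\ell-\log5}\leq\frac{4\pi}\ell.
\end{equation}
If $c_0|f|\leq|\zeta|\leq2|f|$, then $\kappa\leq|\zeta|^2$. Consequently $|\nabla s|\geq1/(2|f|)$ and $|s|\leq C\ell$, and so
\begin{equation}\label{w3}
w(\zeta)\geq\frac c{|f|^2\ell^2}\qquad\text{for }c_0|f|\leq|\zeta|\leq2|f|.
\end{equation}

For a constant $\varepsilon\in(0,1)$, to be fixed below, set
\[
h=\frac{\varepsilon|f|}\ell,\qquad g=\alpha\cdot f+\beta h.
\]
Then $0<h\leq|f|$, $|g|\leq1/5$ and $|\nabla h|\leq2\varepsilon|\nabla f|/\ell$. Apply Lemma \ref{stokes}(a) with $\varphi=\eta^2$ and $\omega=\Phi_{\xi_1}d\xi_2-\Phi_{\xi_2}d\xi_1$. By \eqref{w1},
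\begin{align*}
3K\int\eta^2w(g)J(g)&\leq6K\int|\eta||\nabla\eta|\sqrt{w(g)}\,|\nabla g|\\
&\leq\int\eta^2w(g)|\nabla g|^2+9K^2\int|\nabla\eta|^2.
\end{align*}
All these integrals are finite, because $w$ is bounded. Multiply \eqref{pw} by $\eta^2w(g)$ and integrate. The terms containing $|\nabla g|^2$ cancel, and we obtain
\[
\int\eta^2w(g)|\alpha\cdot\nabla f|^2\leq C\int|\nabla\eta|^2+C\int\eta^2w(g)\left(W^2|f|^2+\varepsilon^2\frac{|\nabla f|^2}{\ell^2}\right).
\]

Now take expectations. Lemma \ref{avg}, together with \eqref{w2} and \eqref{w3}, shows that at almost every point
\[
\E\,w(g)\leq\frac C{h|f|\ell}=\frac C{\varepsilon|f|^2},\qquad
\E\left[w(g)|\alpha\cdot\nabla f|^2\right]\geq c\,\frac{|\nabla f|^2}{|f|^2\ell^2}.
\]
Hence
\[
\int\eta^2\frac{|\nabla f|^2}{|f|^2\ell^2}\leq C\int|\nabla\eta|^2+\frac C\varepsilon\int\eta^2W^2+C\varepsilon\int\eta^2\frac{|\nabla f|^2}{|f|^2\ell^2},
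\]
where $C$ is independent of $\varepsilon$ and $\tau$. The last integral is finite by \eqref{away}. Choosing $\varepsilon$ with $C\varepsilon\leq1/2$ proves \eqref{logest} under the assumption \eqref{away}.

Let now $f$ be as in the theorem. For $0<\tau\leq1/20$, the map $f_\tau=(f,\tau)$ with values in $\C^{m+1}$ satisfies \eqref{dirac} and \eqref{away}. It therefore satisfies \eqref{logest}. In particular, the positive functions $\phi_\tau=\log\log(1/|f_\tau|)$ have gradients that are bounded in $L^2_{loc}(\Omega)$, uniformly in $\tau$.

Since $f\not\equiv0$, the functions $\phi_\tau$ are uniformly bounded on a fixed set of positive measure. As $\Omega$ is connected, the Poincar\'e inequality shows that they are bounded in $W^{1,2}_{loc}(\Omega)$. They increase to $\log\log(1/|f|)$ as $\tau\downarrow0$. Thus this function lies in $W^{1,2}_{loc}(\Omega)$, and $f\neq0$ almost everywhere. Finally, \eqref{logest} for $f$ follows from Fatou's lemma.
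\qed

\section{The size of the sublevel sets}

We now use \eqref{logest} to control the errors in a second averaging argument. Let $f,W,N$ be as in Theorem \ref{negpower}, with $\varepsilon_0\leq1$. For $0<\tau\leq1$ set
\[
F=\frac{e^{-N}}{40}(f,\tau),\qquad \ell=\log\frac1{|F|}.
\]
The map $F$ takes values in $\C^{m+1}$, is bounded away from zero, and satisfies \eqref{dirac}. Moreover,
\begin{equation}\label{Fnorm}
\ell\geq N+\log20,\qquad \|F\|_{L^2(B_{1/2})}\geq e^{-2N}/40.
\end{equation}
We apply Section 2 with $m+1$ in place of $m$. No constant below depends on $\tau$ or $N$.

We begin by choosing a good circle.

\begin{lm}\label{circle}
If $\varepsilon_0=\varepsilon_0(\lambda,m,p)$ is small enough, there is $\rho\in(\frac12,\frac34)$ such that the trace of $F$ lies in $W^{1,2}(\partial B_\rho)$ and
\begin{gather}
\ell\leq C_0N\ \text{ on }\partial B_\rho,\qquad \int_{\partial B_\rho}\frac{|\nabla F|}{|F|}\leq CN,\label{bd}\\
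\int_{B_\rho}\frac{|\nabla F|^2}{|F|^2\ell^2}\leq C,\qquad \int_{B_\rho}W^2\ell^2\leq CN^2.\label{int}
\end{gather}
\end{lm}

\begin{proof}
Put $Q=|\nabla F|/(|F|\ell)$ and $q=2p/(p-2)$. Theorem \ref{loglog} gives $\|Q\|_{L^2(B_{3/4})}\leq C$, and we have $|\nabla\log\ell|\leq Q$. Define $L\geq1$ by letting $\log L$ be the mean of $\log\ell$ over $B_{3/4}$. By the inequalities of Poincar\'e and Trudinger \cite{T}, a function of mean zero and bounded Dirichlet energy on a disc has bounded exponential moments of every order. Hence
\begin{equation}\label{moments}
\|\log(\ell/L)\|_{L^2(B_{3/4})}\leq C,\qquad \|\ell\|_{L^q(B_{3/4})}\leq CL.
\end{equation}

By Fubini's theorem, we can choose $\rho\in(\frac12,\frac34)$ such that the trace of $F$ lies in $W^{1,2}(\partial B_\rho)$, its derivative is the tangential part of $\nabla F$, and
\[
\int_{\partial B_\rho}\left(Q^2+|\log(\ell/L)|^2\right)\leq C.
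\]
The Sobolev embedding on the circle gives
\begin{equation}\label{oncircle}
L/C_1\leq\ell\leq C_1L\ \text{ on }\partial B_\rho,\qquad
\int_{\partial B_\rho}\frac{|\nabla F|}{|F|}=\int_{\partial B_\rho}Q\ell\leq CL.
\end{equation}
In view of \eqref{moments}, \eqref{oncircle} and H\"older's inequality, it remains to show that $L\leq CN$.

Apply Lemma \ref{dist} and Lemma \ref{stokes}(b), with $\omega=\xi_1d\xi_2$, to each component of $F$. This gives
\[
\int_{B_\rho}|\nabla F|^2\leq K\int_{\partial B_\rho}|F||\nabla F|+K^2\varepsilon_0^2\|F\|_{L^q(B_\rho)}^2.
\]
We also have the Sobolev inequality
\[
\|F\|_{L^q(B_\rho)}^2\leq C\int_{B_\rho}|\nabla F|^2+C\int_{\partial B_\rho}|F|^2.
\]
For small $\varepsilon_0$, these two inequalities and \eqref{oncircle} yield
\[
\|F\|_{L^q(B_\rho)}^2\leq C\int_{\partial B_\rho}\left(|F||\nabla F|+|F|^2\right)\leq CLe^{-2L/C_1}\leq Ce^{-L/C_1}.
\]
By \eqref{Fnorm}, the left side is at least $ce^{-4N}$. Hence $L\leq CN$.
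\end{proof}

Estimate \eqref{int} bounds the Dirichlet energy of $\min\{\ell,t\}$ by $Ct^2$. The next lemma improves this to linear growth in $t$, which is the growth produced by a zero of finite order.

\begin{lm}\label{linear}
For every $t\geq1$,
\[
\int_{B_\rho\cap\{\ell\leq t\}}\frac{|\nabla F|^2}{|F|^2}\leq CNt.
\]
\end{lm}

\begin{proof}
This time we take
\[
h=\frac{N|F|}{\ell^2},\qquad g=\alpha\cdot F+\beta h,\qquad w(\zeta)=\frac1{|\zeta|^2+e^{-2t}}.
\]
By \eqref{Fnorm}, we have $0<h\leq|F|$ and $|\nabla h|\leq2N|\nabla F|/\ell^2$. In particular $|g|\leq1$ and $|\nabla g|\leq3|\nabla F|$. Also $\int_{|\zeta|\leq1}w\leq Ct$.

On $\{\ell\leq t\}$ we have $e^{-t}\leq|F|$, and hence $w(g)\geq1/(5|F|^2)$. At every point, Lemma \ref{avg}(a) gives
\[
\E\,w(g)\leq\frac{Ct\ell^2}{N|F|^2}.
\]
Multiply \eqref{pw} by $w(g)$, integrate over $B_\rho$ and take expectations. We obtain
\[
\int_{B_\rho\cap\{\ell\leq t\}}\frac{|\nabla F|^2}{|F|^2}
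\leq C\,\E\left|\int_{B_\rho}w(g)J(g)\right|+Ct\int_{B_\rho}\left(\frac{W^2\ell^2}N+N\frac{|\nabla F|^2}{|F|^2\ell^2}\right).
\]
The last term is at most $CNt$ by \eqref{int}. So it suffices to prove
\begin{equation}\label{jac}
\E\left|\int_{B_\rho}w(g)J(g)\right|\leq CNt.
\end{equation}

Define
\[
\Psi(\xi_1+i\xi_2)=\int_0^{\xi_1}\!\!\int_0^{\xi_2}w(s_1+is_2)\,ds_2\,ds_1,\qquad \Psi_k=\frac{\partial\Psi}{\partial\xi_k}.
\]
For $|\zeta|\leq1$ we have
\begin{equation}\label{Psi}
|\Psi(\zeta)|\leq Ct,\qquad |\Psi_k(\zeta)|\leq\frac\pi2\left(\xi_k^2+e^{-2t}\right)^{-1/2},\quad k=1,2.
\end{equation}
Both $\Psi_2\,d\xi_2$ and $-\Psi_1\,d\xi_1$ are primitives of $w\,d\xi_1\wedge d\xi_2$, and their difference is $d\Psi$. We interpolate between them with the function $\chi=|\re F|^2/|F|^2$, which satisfies $|\nabla\chi|\leq4|\nabla F|/|F|$. Lemma \ref{stokes}(b) and an integration by parts on the circle give
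\begin{equation}\label{split}
\int_{B_\rho}w(g)J(g)=\int_{\partial B_\rho}\Big((1-\chi)\Psi_2(g)\,d\im g-\chi\Psi_1(g)\,d\re g-\Psi(g)\,d\chi\Big).
\end{equation}

At a point where $\re F\neq0$, the variable $\re g$ takes values in $[-1,1]$. By \eqref{onedim}, its density is at most $C/|\re F|$. Thus \eqref{Psi} implies
\[
\chi\,\E|\Psi_1(g)|\leq\frac{C\chi}{|\re F|}\int_{-1}^1\frac{d\xi}{(\xi^2+e^{-2t})^{1/2}}\leq\frac{Ct}{|F|}.
\]
The final bound also holds where $\re F=0$, since $\chi=0$ there. In the same way, $(1-\chi)\E|\Psi_2(g)|\leq Ct/|F|$. Hence the expectation of the absolute value of \eqref{split} is at most $Ct\int_{\partial B_\rho}|\nabla F|/|F|$. Now \eqref{jac} follows from \eqref{bd}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{negpower}:}
For $t\geq2C_0N$, put $\psi=(\min\{\ell,t\}-t/2)_+$. By \eqref{bd}, $\psi\in W_0^{1,2}(B_\rho)$. Lemma \ref{linear} gives $\|\nabla\psi\|_{L^2}^2\leq CNt$, and $\psi=t/2$ on $\{\ell\geq t\}$. If $\psi\not\equiv0$, Moser's inequality \cite{Mo} states that
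\[
\int_{B_\rho}\exp\left(4\pi\psi^2/\|\nabla\psi\|_{L^2}^2\right)\leq C.
\]
It follows, also when $\psi\equiv0$, that
\[
|B_\rho\cap\{\ell\geq t\}|\leq Ce^{-2ct/N}\qquad(t\geq2C_0N)
\]
for some $c>0$. Integration in $t$ gives $\int_{B_\rho}e^{c\ell/N}\leq C$. Since $e^\ell\geq(|f|^2+\tau^2)^{-1/2}$, the theorem follows on letting $\tau\downarrow0$.
\qed

\medskip
By Jensen's inequality, Theorem \ref{negpower} gives
\[
\left(\frac1{\pi r^2}\int_{B_r}|f|^2\right)^{-c/(2N)}\leq\frac1{\pi r^2}\int_{B_r}|f|^{-c/N}\leq\frac C{r^2}
\]
for $r\leq1/2$. Thus, under its hypotheses,
\begin{equation}\label{order}
\|f\|_{L^2(B_r)}\geq r^{CN}\qquad(0<r\leq1/2).
\end{equation}
Our proof of \eqref{order} needs $p>2$. At the endpoint we have only Theorem \ref{loglog}, and we leave the following open.

\begin{ques}
Can a nontrivial bounded $W^{1,2}$ solution of \eqref{dirac} vanish to infinite order when $\sigma$ is measurable and $W\in L^2$?
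\end{ques}

\section{Second order systems}

In order to apply these estimates, we convert \eqref{sys} into \eqref{dirac}. We use the following theorem of Meyers \cite{Mey}. There is $q_0=q_0(\lambda)>2$ such that, for $2\leq q\leq q_0$, the map $z\mapsto\dv(\sigma\nabla z)$ is an isomorphism from $W_0^{1,q}$ onto $W^{-1,q}$ on every disc. The norm of its inverse is bounded in terms of $\lambda$, $q$ and the radius. The same holds for $\sigma^T$.

Fix $q=\min\{q_0,(p+2)/2\}$, so that $2<q<p$. On a disc,
\begin{equation}\label{emb}
L^s\subset W^{-1,q}\qquad\text{if }\ \frac1s\leq\frac12+\frac1q.
\end{equation}
In the next two lemmas, $u\in W^{1,2}(B_2;\R^m)$ solves \eqref{sys} and
\begin{equation}\label{small}
\|A\|_{L^p(B_2)}+\|B\|_{L^p(B_2)}+\|V\|_{L^{p/2}(B_2)}\leq\varepsilon_1,
\end{equation}
where $\varepsilon_1=\varepsilon_1(\lambda,m,p)$ is sufficiently small.

\begin{lm}\label{reg}
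We have
\begin{gather}
\|\nabla u\|_{L^2(B_{3r/2})}\leq\frac Cr\|u\|_{L^2(B_{2r})}\qquad(0<r\leq1),\label{cacc}\\
\|u\|_{L^\infty(B_1)}+\|\nabla u\|_{L^q(B_1)}\leq C\|u\|_{L^2(B_2)}.\label{sup}
\end{gather}
\end{lm}

\begin{proof}
Test \eqref{sys} with $\eta^2u$, where $\eta\in C_c^\infty(B_2)$. By H\"older's inequality and the Sobolev inequality $\|\eta u\|_{L^{2p/(p-2)}}\leq C\|\nabla(\eta u)\|_{L^2}$, the lower order terms are bounded by
\[
C\varepsilon_1\left(\|\eta\nabla u\|_{L^2}^2+\|u\nabla\eta\|_{L^2}^2\right).
\]
They can be absorbed, and \eqref{cacc} follows.

Next take $\eta\in C_c^\infty(B_{3/2})$ with $\eta=1$ on $B_1$. Then
\[
\dv(\sigma\nabla(\eta u))=\eta\big(B_j\partial_ju+Vu-\partial_i(A_iu)\big)+\nabla\eta\cdot\sigma\nabla u+\dv(u\,\sigma\nabla\eta).
\]
By \eqref{emb} and the embeddings $W^{1,2}\subset L^s$ for $s<\infty$, the right side has $W^{-1,q}$ norm at most $C\|u\|_{W^{1,2}(B_{3/2})}$. Meyers' theorem, \eqref{cacc} and the embedding $W^{1,q}\subset L^\infty$ give \eqref{sup}.
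\end{proof}

We now construct a conjugate of $u$ from an invertible matrix solution of the adjoint system. This is a matrix version of the multiplier method used in \cite{A}, and it has the same form as Rivi\`ere's conservation law \cite{Ri}.

\begin{lm}\label{conj}
For each $0<r\leq1/2$ there is $v\in W^{1,q}(B_1;\R^m)$ such that $f=u+iv$ satisfies \eqref{dirac} in $B_1$ with $\|W\|_{L^q(B_1)}\leq C\varepsilon_1$, and
\begin{equation}\label{fbounds}
\|f\|_{L^\infty(B_1)}\leq C_2\|u\|_{L^2(B_2)},\qquad \|f\|_{L^2(B_r)}\leq C_2\|u\|_{L^2(B_{2r})}.
\end{equation}
The constants $C$ and $C_2\geq1$ do not depend on $r$.
\end{lm}

\begin{proof}
We seek a field $M=I+Z$ of $m\times m$ matrices, with $Z\in W_0^{1,q}(B_1)$, such that
\begin{equation}\label{adj}
\partial_jY_j=(\partial_iM)A_i+MV,\qquad\text{where }Y_j=\sigma_{ij}\partial_iM+MB_j.
\end{equation}
By \eqref{emb} and \eqref{small}, the linear map
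\[
M\mapsto(\partial_iM)A_i+MV-\partial_j(MB_j)
\]
has norm at most $C\varepsilon_1$ from $W^{1,q}$ to $W^{-1,q}$. Meyers' theorem for $\sigma^T$ and the contraction principle give a solution with $\|Z\|_{W^{1,q}}\leq C\varepsilon_1$. For small $\varepsilon_1$ we have $|Z|\leq1/2$. Thus $M^{-1}$ exists, is bounded, and lies in $W^{1,q}$.

Put $X_i=\sigma_{ij}\partial_ju+A_iu$. From \eqref{sys} and \eqref{adj} we get, in the sense of distributions,
\[
\partial_i(MX_i)=Y_j\partial_ju+\big((\partial_iM)A_i+MV\big)u=\partial_j(Y_ju).
\]
The product rules are valid here because $u$ and $M$ lie in $W^{1,q}(B_1)$. Hence there is $z\in W^{1,q}(B_1;\R^m)$ with
\[
\nabla^\perp z=MX-Yu,\qquad \int_{B_r}z=0.
\]
Set $v=M^{-1}z$. Since $\nabla^\perp z=M\nabla^\perp v+(\nabla^\perp M)v$, we have
\[
\sigma\nabla u-\nabla^\perp v=-Au+M^{-1}Yu+M^{-1}(\nabla^\perp M)v.
\]
This gives \eqref{dirac} with $W=C(|A|+|B|+|\nabla M|)$.

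Finally, $|\nabla z|\leq C(|\nabla u|+W|u|)$. Morrey's inequality and \eqref{sup} bound the oscillation of $z$ on $B_1$ by $C\|u\|_{L^2(B_2)}$. As $z$ has mean zero on $B_r$, the first estimate in \eqref{fbounds} follows. The second follows from the Sobolev--Poincar\'e inequality and \eqref{cacc}, because
\begin{align*}
\|z\|_{L^2(B_r)}\leq C\|\nabla z\|_{L^1(B_r)}&\leq Cr\|\nabla u\|_{L^2(B_r)}+C\|W\|_{L^2(B_r)}\|u\|_{L^2(B_r)}\\
&\leq C\|u\|_{L^2(B_{2r})}.\qedhere
\end{align*}
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Rescale $B_R(x_0)$ to $B_2$. This preserves \eqref{ell}. It multiplies the norms of $A$ and $B$ by $(R/2)^{1-2/p}$, and the norm of $V$ by $(R/2)^{2-4/p}$. So \eqref{small} holds if $R_0$ is small enough.

If $u=0$ on $B_{1/2}$, then \eqref{three} is trivial. Otherwise put
\[
N=1+\log\frac{\|u\|_{L^2(B_2)}}{\|u\|_{L^2(B_{1/2})}}.
\]
Let $0<r\leq1/2$, and let $f$ be given by Lemma \ref{conj} for the radius $r/2$. Since $|f|\geq|u|$, the map $f/(C_2\|u\|_{L^2(B_2)})$ satisfies the hypotheses of Theorem \ref{negpower}, with $q$ in place of $p$ and $N+\log C_2$ in place of $N$. By \eqref{order} and \eqref{fbounds},
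\begin{equation}\label{lower}
\|u\|_{L^2(B_r)}\geq(r/2)^{CN}\|u\|_{L^2(B_2)}.
\end{equation}
With $\theta=1/(C\log(2/r))$, this says that
\[
e^{-N}\leq\left(\|u\|_{L^2(B_r)}/\|u\|_{L^2(B_2)}\right)^\theta,
\]
which is \eqref{three}.

Let $S$ be the set of points at which $u$ vanishes to infinite order. If $x_0\in S$, then \eqref{lower} fails for small $r$. Hence $u=0$ on $B_{R/4}(x_0)$ whenever $R\leq R_0$ and $\overline{B_R(x_0)}\subset\Omega$. These radii can be chosen locally uniformly in $x_0$, so $S$ is both open and closed in $\Omega$. If $S\neq\emptyset$, it follows that $u\equiv0$.

For the last assertion we argue as de Figueiredo and Gossez \cite{FG}. Let $x_0$ be a density point of $\{u=0\}$, and use balls centred at $x_0$. As $r\to0$, the inequalities of H\"older and Sobolev and \eqref{cacc} give
\begin{align*}
\|u\|_{L^2(B_r)}&\leq|B_r\cap\{u\neq0\}|^{1/4}\|u\|_{L^4(B_r)}\\
&\leq o(1)\left(\|u\|_{L^2(B_r)}+r\|\nabla u\|_{L^2(B_r)}\right)\leq o(1)\|u\|_{L^2(B_{2r})}.
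\end{align*}
Iteration shows that $x_0\in S$, and so $u\equiv0$.
\qed

\medskip
In non-divergence form no multiplier is needed. As in \cite{BN}, we use the complex gradient.

\medskip
\noindent{\bf Proof of Theorem \ref{nondiv}:}
We may assume $p<\infty$. Define
\[
\sigma=\begin{pmatrix}a_{11}/a_{22}&2a_{12}/a_{22}\\0&1\end{pmatrix},\qquad
f=(\partial_1u-i\partial_2u,\ u)\in W^{1,2}_{loc}(\Omega;\C^{2m}).
\]
Since $\sigma\xi\cdot\xi=a_{ij}\xi_i\xi_j/a_{22}$, condition \eqref{ell} holds with $\lambda^2/4$ in place of $\lambda$. We compute
\[
\D(\partial_1u-i\partial_2u)=\left(\frac{a_{ij}\partial_i\partial_ju}{a_{22}},\ 0\right),\qquad \D u=\sigma\nabla u.
\]
Thus $f$ satisfies \eqref{dirac} with $W=C(1+b)$.

We have $\dv(\sigma\nabla\re f)=\dv(\D f)$, and $\D f\in L^s_{loc}$ for all $s<p$. After a cutoff, Meyers' theorem gives $\re f\in W^{1,s}_{loc}$ for some $s\in(2,p)$. The same holds for $\im f$, because $\nabla^\perp\im f=\sigma\nabla\re f-\D f$. In particular, $f$ is locally bounded.

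Suppose that $u\not\equiv0$. Applying Theorem \ref{loglog} to multiples of $f$ on an exhaustion of $\Omega$ by relatively compact connected open sets, we find that $f\neq0$ almost everywhere. Since $\nabla u=0$ almost everywhere on $\{u=0\}$, this set has measure zero.

Let $x_0\in\Omega$. After rescaling a small ball around $x_0$ to $B_1$, a multiple of $f$ satisfies the hypotheses of Theorem \ref{negpower} for some finite $N$. By \eqref{order}, $f$ does not vanish to infinite order at $x_0$. The interpolation inequality
\[
\|\nabla u\|_{L^2(B_r)}^2\leq C\|u\|_{L^2(B_r)}\left(\|\nabla^2u\|_{L^2(B_r)}+r^{-2}\|u\|_{L^2(B_r)}\right)
\]
then shows that $u$ does not vanish to infinite order at $x_0$ either.
\qed

\section{Systems with two different principal parts}

We conclude with the example. It follows the classical scheme of Pli\'s \cite{P}, in which modes of increasing frequency take over from one another. Here consecutive modes are placed in different components.

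\medskip
\noindent{\bf Proof of Theorem \ref{example}:}
Let $n_0$ be a large integer and $I=(-1,1/n_0)$. For $x>0$ write $t=1/x$, and for $n\geq n_0$ define
\[
S_n(x)=\frac{t^3}3+n(t-n)^2.
\]
Primes denote derivatives in $x$. For $|t-n|\leq1$ we have $S_n'=-n^4+O(n^3)$ and $S_n''=O(n^5)$. Therefore
\[
b_n:=n^{-8}\left((S_n')^2-S_n''\right)=1+O(1/n),
\]
and $e^{-S_n}\cos(n^4y)$ is annihilated by $\partial_x^2+b_n\partial_y^2$.

Choose $\varphi\in C_c^\infty(-\frac78,\frac78)$ with $\varphi=1$ on $[-\frac34,\frac34]$. For $j=1,2$, set $u_j=0$ for $x\leq0$ and
\[
u_j(x,y)=\sum_{\substack{n\geq n_0\\ n\equiv j\ (\mathrm{mod}\ 2)}}\varphi(t-n)\,e^{-S_n(x)}\cos(n^4y)\qquad\text{for }x>0.
\]
The terms of each sum have disjoint supports. Every derivative of the $n$-th term is bounded by a polynomial in $n$ times $e^{-(n-1)^3/3}$, so $u_j$ is smooth.

Let $a_j=b_n$ where $|t-n|\leq\frac78$ and $n\equiv j\pmod 2$. Interpolate linearly between these intervals, extend by a constant beyond the first of them, and put $a_j=1$ for $x\leq0$. Then $a_j$ is continuous on $I$. It takes values in $[\frac12,2]$ if $n_0$ is large.

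The function $\partial_x^2u_j+a_j\partial_y^2u_j$ vanishes except where $\frac34\leq|t-n|\leq\frac78$ for some $n\equiv j\pmod 2$. There it is bounded by $Cn^6e^{-S_n}$. At such a point of $I\times\R$, one of the integers $k=n\pm1$ satisfies $k\geq n_0$ and $|t-k|\leq\frac14$. The other component of $u$ equals $e^{-S_k}\cos(k^4y)$ near this point, so $|u|+|\nabla u|\geq e^{-S_k}$. Moreover,
\[
S_n-S_k\geq\frac{9n}{16}-\frac{n+1}{16}=\frac n2-\frac1{16}.
\]
Since $n^6e^{-n/2}$ is bounded, the required differential inequality follows.
\qed

\begin{thebibliography}{AKS}

\bibitem[A]{A} G. Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. 386 (2012), 669--676.

\bibitem[AE]{AE} G. Alessandrini and L. Escauriaza, \emph{Null-controllability of one-dimensional parabolic equations}, ESAIM Control Optim. Calc. Var. 14 (2008), 284--293.

\bibitem[AM]{AM} G. Alessandrini and R. Magnanini, \emph{Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions}, SIAM J. Math. Anal. 25 (1994), 1259--1268.

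\bibitem[AKS]{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. 4 (1962), 417--453.

\bibitem[BN]{BN} L. Bers and L. Nirenberg, \emph{On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications}, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, Rome, 1955, 111--140.

\bibitem[B]{B} B. Bojarski, \emph{Generalized solutions of a system of differential equations of first order and of elliptic type with discontinuous coefficients}, Mat. Sb. 43 (1957), 451--503.

\bibitem[C]{C} T. Carleman, \emph{Sur un probl\`eme d'unicit\'e pour les syst\`emes d'\'equations aux d\'eriv\'ees partielles \`a deux variables ind\'ependantes}, Ark. Mat. Astr. Fys. 26B (1939), no. 17.

\bibitem[FG]{FG} D. G. de Figueiredo and J.-P. Gossez, \emph{Strict monotonicity of eigenvalues and unique continuation}, Comm. Partial Differential Equations 17 (1992), 339--346.

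\bibitem[F]{F} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001), 3078--3086.

\bibitem[KO]{KO} I. Kangasniemi and J. Onninen, \emph{On the heterogeneous distortion inequality}, Math. Ann. 384 (2022).

\bibitem[KT]{KT} H. Koch and D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001), 339--360.

\bibitem[MV]{MV} J. Manfredi and E. Villamor, \emph{An extension of Reshetnyak's theorem}, Indiana Univ. Math. J. 47 (1998), 1131--1145.

\bibitem[Mes]{Mes} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992), 343--361.

\bibitem[Mey]{Mey} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

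\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem[Mo]{Mo} J. Moser, \emph{A sharp form of an inequality by N. Trudinger}, Indiana Univ. Math. J. 20 (1971), 1077--1092.

\bibitem[OZ]{OZ} J. Onninen and X. Zhong, \emph{Mappings of finite distortion: a new proof for discreteness and openness}, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008), 1097--1102.

\bibitem[PZ]{PZ} Y. Pan and Y. Zhang, \emph{Unique continuation for $\bar\partial$ with square-integrable potentials}, New York J. Math. 29 (2023).

\bibitem[P]{P} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem[Ri]{Ri} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007), 1--22.

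\bibitem[Ro]{Ro} J.-P. Rosay, \emph{Uniqueness in rough almost complex structures, and differential inequalities}, Ann. Inst. Fourier 60 (2010), 2261--2273.

\bibitem[T]{T} N. S. Trudinger, \emph{On imbeddings into Orlicz spaces and some applications}, J. Math. Mech. 17 (1967), 473--483.

\end{thebibliography}

\end{document}
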